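\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{hyperref}
\theoremstyle{definition}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}[lemma]{Definition}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathscr{E}}
\newcommand{\U}{\mathscr{U}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Alexandrov's Theorem in Polynomial Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For a convex polyhedral metric on the sphere, we construct a convex potential whose unique minimizer is the vector of dihedral angles of Alexandrov's polyhedron. Its gradient flow converges from every initial value. We deduce that the polyhedron can be computed to accuracy $\eps$ in time polynomial in the number of vertices, in $\log(1/\eps)$ and in the logarithm of the condition number of the metric. Neither the edges nor any nondegeneracy of the polyhedron need be known. The proofs use a discrete Laplacian on vertex figures and a polyhedral form of Herglotz's integral formula.
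\end{abstract}

\section{Introduction}
Alexandrov proved that every polyhedral metric of nonnegative curvature on the sphere is the metric of a unique convex polyhedron \cite{Al}. His proof does not say how to find that polyhedron. An efficient reconstruction is a long-standing problem of computational geometry, even in the setting of Cauchy's rigidity theorem, where the edges are given (see \cite[Chapter 23]{DO}).

Bobenko and Izmestiev \cite{BI} gave a constructive proof. They deform a polyhedron with singular radial edges until the singularities disappear. Their functional is neither convex nor concave, unlike the one for convex caps \cite{Iz}, so the solution is found by following a differential equation. Kane, Price and Demaine \cite{KPD} turned this into a pseudopolynomial algorithm. Its running time is polynomial in the number of vertices, in $1/\eps$, in the ratio of the largest to the smallest distance between vertices, and in the reciprocals of the smallest curvature and cone angle. It is therefore exponential in the number of digits of the input and of the output. This is the best general bound known to us.

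Circle packings behave much better. There the curvature is the gradient of a convex potential \cite{CdV,CL}. In his work on the combinatorial Calabi flow, Ge \cite{Ge} reads the Jacobian of the curvature map as a discrete Laplacian, controls the flow by the convexity and properness of the potential, and observes that any method of minimizing the potential computes the packing. The last observation suggests seeking such a potential for Alexandrov's problem. At each vertex we introduce a potential whose gradient consists of dihedral angles and whose Hessian is a discrete Laplacian. After one variable is eliminated, this potential is concave. The conjugates of the vertex potentials add up to a convex function of the unknown dihedral angles, and its minimizer is the polyhedron. This gives an algorithm that depends only logarithmically on the accuracy and on the numerical parameters above.

The construction borrows two ideas. The singular vertex figures, and the use of the area of their polar polygons to control the Hessian, come from \cite{BI}. The global inequality is modelled on Herglotz's proof of the rigidity of ovaloids \cite{He}. His formula shows that, on a smooth ovaloid with Gauss curvature $K$, the second fundamental form minimizes $\int\operatorname{tr}B$ among positive definite Codazzi tensors $B$ with $\det B\ge K$. This is a convex problem. We use it only as motivation.

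\subsection{Convex polyhedral metric}
Let $X$ be an oriented sphere with a flat metric that has cone points $1,\dots,n$, where $n\ge4$. We write $\omega_i$ for the cone angle at $i$ and assume that the curvature $\delta_i=2\pi-\omega_i$ is positive. By Alexandrov's theorem, $X$ is isometric to the boundary of a convex polyhedron $P\subset\R^3$ with vertices $x_1,\dots,x_n$, and $P$ is unique up to congruence. We allow $P$ to be a convex polygon, whose boundary then consists of two sheets.

\begin{definition}
A \emph{candidate system} is a set $\E$ of shortest paths between distinct cone points, at most one for each pair, which contains every edge of $P$ and has at least three members at each cone point. Its \emph{table} consists of the angles $\omega_i$, the lengths $\ell_{ij}$, and the initial directions $\varphi_{ij}\in\R/\omega_i\Z$ at $i$ of the paths $ij\in\E$.
\end{definition}

An edge of $P$ is the only shortest path between its ends. Thus any choice of one shortest path for every pair of cone points is a candidate system, and no knowledge of $P$ is needed to make this choice.

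We scale the metric so that $\sum_{\E}\ell_{ij}=1$. Then any two cone points are at distance at most $1$. A \emph{condition number} is any $\Lambda\ge n$ such that all curvatures $\delta_i$, and all distances in $X$ between distinct cone points, are at least $1/\Lambda$. Throughout, $C$ denotes an absolute constant and $c$ a positive quantity with $c\ge\Lambda^{-C}$. Both may change from line to line.

\subsection{Dihedral angles and the reconstruction problem}
For $ij\in\E$ let $\theta^*_{ij}\in[0,\pi]$ be the exterior dihedral angle of $P$ along $ij$. It is $0$ when $ij$ is not an edge, and $\pi$ when $P$ is a polygon and $ij$ is one of its sides. The problem is to compute $\theta^*$, and from it the points $x_i$, given only the table. The number $\Lambda$ does not bound the thickness of $P$ or its nonzero dihedral angles from below, and our estimates do not involve these quantities.

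The following bound is proved in Appendix \ref{app-sep}.

\begin{lemma}\label{separation}
At each cone point, the angle between two consecutive directions of $\E$ lies in $[c,\pi-c]$.
\end{lemma}

\section{The Bending Potential}
\subsection{Definition of the bending potential}
Fix a cone point and drop its index. Let $\varphi_1,\dots,\varphi_d\in\R/\omega\Z$ be the directions of $\E$ in cyclic order, $d\ge3$. The $j$th \emph{gap} is the arc from $\varphi_j$ to $\varphi_{j+1}$, and its length is $\sigma_j$.

Consider continuous functions $u$ on $\R/\omega\Z$ that solve $u''+u=0$ in every gap. Since $\sigma_j<\pi$, such a function is determined by its values $u_j=u(\varphi_j)$, and we identify it with a vector in $\R^d$. We write $\ip{\theta}{u}=\sum_j\theta_ju_j$ and $\|u\|=\max_j|u_j|$. The \emph{kinks} of $u$ are
\[
m_j(u)=u'(\varphi_j+)-u'(\varphi_j-).
\]
They also determine $u$, because
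\[
u=\sum_jm_j(u)\Gamma_j,\qquad
\Gamma_j(\varphi_j+s)=\frac{\cos(s-\omega/2)}{2\sin(\omega/2)}\quad(0\le s\le\omega).
\]
Note that $\Gamma_j(\varphi_l)=\Gamma_l(\varphi_j)$. Let $\U$ be the cone of functions whose kinks are all nonnegative. In the $j$th gap, $\sqrt{u^2+u'^2}$ is a constant $A_j(u)$. Put $\rho_0(u)=\max_jA_j(u)$. By Lemma \ref{separation}, the maps $u\mapsto m$, $m\mapsto u$ and $u\mapsto A_j$ are $(1/c)$-Lipschitz.

\begin{definition}
For $u\in\U$ and $\rho\ge\rho_0(u)$, set $w=\sqrt{\rho^2-u^2}$, $h=\sqrt{\rho^2-u^2-u'^2}$ and
\begin{equation}\label{def-F}
F(u,\rho)=2\pi\rho-\int_0^\omega\Big(u'\arcsin\frac{u'}{w}+h\Big)\,ds ,
\end{equation}
where the integrand is $0$ when $w=0$. The \emph{vertex potential} is
\[
\Psi(u)=\min_{\rho\ge\rho_0(u)}F(u,\rho).
\]
\end{definition}

The function $F$ is continuous and homogeneous of degree one, and
\begin{equation}\label{proper}
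\delta\rho-10\rho_0(u)\le F(u,\rho)\le2\pi\rho .
\end{equation}
Hence the minimum is attained, and $\Psi$ is continuous and homogeneous of degree one.

Now restore the index $i$. For $\theta\in[0,\pi]^{\E}$, let $\theta_i$ be the vector of those entries that belong to paths at $i$.

\begin{definition}
The \emph{bending potential} is
\begin{equation}\label{def-G}
G(\theta)=\sum_{ij\in\E}\ell_{ij}\theta_{ij}+\sum_{i=1}^n\Phi_i(\theta_i),\qquad
\Phi_i(\theta_i)=\max_{0\le m_j(u)\le3}\big(\Psi_i(u)-\ip{\theta_i}{u}\big).
\end{equation}
We put $G=+\infty$ outside $[0,\pi]^{\E}$. The \emph{bending flow} is $\dot\theta\in-\partial G(\theta)$, where $\partial G$ is the subdifferential.
\end{definition}

\begin{remark}
The function $G$ depends only on the table. Each $\Phi_i$ is nonnegative, and it is convex because it is a maximum of affine functions. We shall see that $\Phi_i$ vanishes at the dihedral angles of $P$, so $\sum\Phi_i$ plays the part of the Calabi energy. No condition prevents two paths with positive $\theta$ from crossing. The minimization selects the edges by itself.
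\end{remark}

\subsection{Main properties of the bending potential}
We prove in Section \ref{sec-concave} that $\Psi$ is concave, so that $G$ can be evaluated efficiently. The following two theorems are proved in Section \ref{sec-convergence}.

\begin{theorem}\label{thm-potential}
The convex function $G$ has the unique minimizer $\theta^*$, and $G(\theta^*)=\sum_{\E}\ell_{ij}\theta^*_{ij}$. For every $\theta\in[0,\pi]^{\E}$,
\begin{equation}\label{stability}
\max_{ij\in\E}|\theta_{ij}-\theta^*_{ij}|\le\Lambda^C\big(G(\theta)-G(\theta^*)\big)^{1/20}.
\end{equation}
For every initial value in $[0,\pi]^{\E}$, the bending flow exists for all time and converges to $\theta^*$.
\end{theorem}

\begin{theorem}\label{thm-algorithm}
There is a deterministic algorithm which, given the table of a candidate system, a condition number $\Lambda$ and $\eps\in(0,1)$, computes rational points $p_1,\dots,p_n\in\R^3$ such that
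\[
|p_i-x_i|\le\eps\qquad(1\le i\le n)
\]
for some congruent copy of $P$. The number of bit operations, and the number of digits read from the table, are polynomial in $n$, $\log\Lambda$ and $\log(1/\eps)$.
\end{theorem}

The usual forms of the problem reduce to Theorem \ref{thm-algorithm}. The reductions are in Appendix \ref{app-input}.

\begin{corollary}\label{cor-input}
\begin{description}
\item[(1)] Given the combinatorial type and the rational edge lengths of a convex polyhedron with triangulated faces, its vertices can be computed to accuracy $\eps$. The number of bit operations is polynomial in the input size, $\log(1/\eps)$ and $\log(1/\min_i\delta_i)$.
\item[(2)] Let a sphere be glued from Euclidean triangles, with $n\ge4$ vertices and all cone angles at most $2\pi$. Suppose that the longest side is $1$ and all altitudes are at least $1/r$. Then its convex realization can be computed to Hausdorff distance $\eps$. The number of operations of a real RAM is polynomial in $n$, $\log r$ and $\log(1/\eps)$.
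\end{description}
\end{corollary}

\begin{remark}
Part (2) has no dependence on the curvatures. It is stated for the real RAM because it calls known algorithms for shortest paths, which work in that model. We make no attempt to optimize the degrees of the polynomials.
\end{remark}

\section{Concavity of the Vertex Potential}\label{sec-concave}
\subsection{Discrete Laplacian for vertex figures}
Lay the $j$th gap along the equator $e(s)=(\cos s,\sin s,0)$. For $\rho\ge A_j$ there is a unique $y\in\R^3$ with $|y|=\rho$ and $y_3\ge0$ such that $u(s)=y\cdot e(s)$ in this gap. Its third coordinate is $h$. Let $T_j$ be the spherical triangle with the gap as base and apex $y/\rho$. Its legs are $a_j$ and $a_{j+1}$, where
\[
u_j=\rho\cos a_j .
\]
Let $\psi_j$ be its angle at the apex, and $\alpha_j,\alpha_j'$ its angles at $\varphi_j,\varphi_{j+1}$. The triangle is nondegenerate when $\rho>A_j$. Its angles are given by the cosine law, so they remain continuous at $\rho=A_j$ provided that $|u_j|,|u_{j+1}|<\rho$.

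Gluing the $T_j$ along their legs gives a spherical polygon with a cone point. Its exterior angles and its curvature at the cone point are
\[
k_j=\pi-\alpha_j-\alpha'_{j-1},\qquad \kappa=2\pi-\sum_j\psi_j .
\]
We use the polar angle $\tau$ about the cone point as a second coordinate along the boundary. For $f\in\R^d$ put
\[
Q_j(f)=\frac{(f_j^2+f_{j+1}^2)\cos\psi_j-2f_jf_{j+1}}{\sin\psi_j},\qquad Q=\sum_jQ_j .
\]
Thus $Q$ is the Dirichlet form of the Laplacian on a cycle with weights $1/\sin\psi_j$, minus a diagonal term. If $f$ is interpolated by solutions of $f_{\tau\tau}+f=0$, then
\begin{equation}\label{Q-integral}
Q_j(f)=\int_{\text{$j$th gap}}(f_\tau^2-f^2)\,d\tau .
\end{equation}

\begin{proposition}\label{derivatives}
Let $S_j(u_j,u_{j+1},\rho)$ be the integral in \eqref{def-F} over the $j$th gap. For $\rho>A_j$,
\begin{equation}\label{dS}
dS_j=\psi_j\,d\rho+(\alpha_j-\tfrac\pi2)\,du_j+(\alpha'_j-\tfrac\pi2)\,du_{j+1}.
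\end{equation}
Along any straight line in the variables $(u,\rho)$, we have $\ddot S_j=\rho\,Q_j(f)$, where $f_l=\dot a_l$. Consequently, for $\rho>\rho_0(u)$,
\begin{equation}\label{dF}
F=\ip{k}{u}+\rho\kappa,\qquad dF=\ip{k}{du}+\kappa\,d\rho,\qquad \ddot F=-\rho\,Q(f).
\end{equation}
\end{proposition}

\begin{proof}
Let $L(u,u',\rho)$ be the integrand and put $\beta=\arcsin(u'/w)$. Differentiation gives
\[
L_{u'}=\beta,\qquad L_u=-\frac{uh}{w^2},\qquad L_\rho=\frac{\rho h}{w^2}=\frac{d\tau}{ds}.
\]
When $u''+u=0$ we also have $\beta'=-uh/w^2$. So $u$ solves the Euler--Lagrange equation, and only boundary terms remain in the first variation in $u$. At the two ends of the gap, $\beta$ equals $\pi/2-\alpha_j$ and $\alpha'_j-\pi/2$. This proves \eqref{dS}.

By homogeneity,
\[
S_j=\rho\psi_j+(\alpha_j-\tfrac\pi2)u_j+(\alpha'_j-\tfrac\pi2)u_{j+1},
\]
and comparison with \eqref{dS} gives $\rho\dot\psi_j+u_j\dot\alpha_j+u_{j+1}\dot\alpha'_j=0$. Since $\dot u_l=(\dot\rho/\rho)u_l-\rho f_l\sin a_l$, we get
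\[
\ddot S_j=\dot\rho\dot\psi_j+\dot u_j\dot\alpha_j+\dot u_{j+1}\dot\alpha'_j
=-\rho\,\big(f_j\dot\alpha_j\sin a_j+f_{j+1}\dot\alpha'_j\sin a_{j+1}\big).
\]
The base of $T_j$ is fixed, so the cosine and sine laws give
\[
\dot\alpha_j\sin a_j=\frac{f_{j+1}-f_j\cos\psi_j}{\sin\psi_j},
\]
and symmetrically for $\alpha'_j$. Hence $\ddot S_j=\rho Q_j(f)$. Summing over $j$ gives \eqref{dF}.
\end{proof}

Along the boundary, let $g=u/w$ be the cotangent of the distance to the cone point. It solves $g_{\tau\tau}+g=0$ on each great arc. Moreover $g_\tau=\rho u'/(wh)$ is an increasing function of $u'$. So the kinks $b_j$ of $g$, as a function of $\tau$, are nonnegative when $u\in\U$.

\begin{proposition}\label{monotone}
Let $u\in\U$ and $\rho>\rho_0(u)$. Then
\begin{equation}\label{kappa-rho}
\rho\,\partial_\rho\kappa=-Q(g)=\sum_jg_jb_j,\qquad \sum_jb_j=\int g\,d\tau .
\end{equation}
If $\kappa\ge0$, then
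\begin{equation}\label{kappa-lower}
\rho\,\partial_\rho\kappa\ge2\delta-\kappa\,(2+\max g^2).
\end{equation}
In particular, once $\kappa$ is positive it stays positive as $\rho$ increases. Any zero of $\kappa$ in $(\rho_0,\infty)$ is the unique minimizer of $F(u,\cdot)$.
\end{proposition}

\begin{proof}
Varying $\rho$ alone gives $f=g/\rho$. Thus \eqref{kappa-rho} follows from \eqref{dF} and integration by parts in \eqref{Q-integral}.

Suppose $\kappa\ge0$. The maximum of $g$ is nonnegative by \eqref{kappa-rho}, and $g_\tau=0$ on both sides of a maximum point. Insert there an interval of length $\kappa$ on which $g$ is constant. We obtain a function $\tilde g$ on $\R/2\pi\Z$ with $\tilde g_{\tau\tau}+\tilde g\ge0$. It is the support function of a plane convex set $B$, and
\[
2\operatorname{area}(B)=\int(\tilde g^2-\tilde g_\tau^2)\,d\tau=-Q(g)+\kappa(\max g)^2 .
\]
The closed convex spherical curve $\cot a=\tilde g(\tau)$ has length at most $\omega+\kappa$. Its polar set therefore has area at least $\delta-\kappa$. The central projection of this polar set to the tangent plane at the pole is $-B$, and central projection does not decrease area. This proves \eqref{kappa-lower}. The last assertions follow because $\partial_\rho F=\kappa$, and $\partial_\rho\kappa>0$ at every zero of $\kappa$.
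\end{proof}

\subsection{Concavity of the vertex potential}
\begin{theorem}\label{concave}
The function $\Psi$ is concave and $(1/c)$-Lipschitz on $\U$. It is $C^1$ in the interior of $\U$. There the minimizer $\rho(u)$ of $F(u,\cdot)$ is unique, and
\begin{equation}\label{gradient}
\nabla\Psi(u)=k+\kappa\,\nabla\rho_0(u),
\end{equation}
with $k$ and $\kappa$ evaluated at $(u,\rho(u))$. The second term is absent unless $\rho(u)=\rho_0(u)$ and $\kappa>0$.
\end{theorem}

\begin{proof}
By continuity it is enough to work in the interior, where all $m_j>0$. There $|u_j|<\rho_0$ for all $j$, so all angles are continuous up to $\rho=\rho_0$. Call the $j$th gap \emph{maximal} if $A_j=\rho_0$. Since
\[
A_j^2-A_{j-1}^2=m_j\,\big(u'(\varphi_j+)+u'(\varphi_j-)\big),
\]
we have $u'>0$ at the left end of a maximal gap and $u'<0$ at its right end. So at $\rho=\rho_0$ the apex of its triangle lies inside the base, with $\psi_j=\pi$ and $\alpha_j=\alpha'_j=0$. All other gaps have $\psi_j>0$. Put $\kappa_0(u)=\kappa(u,\rho_0(u))$.

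Step 1: the case $\kappa_0<0$. By \eqref{proper} and Proposition \ref{monotone}, $\rho(u)$ is the unique zero of $\kappa$. It is a simple zero, so $\Psi$ is smooth and $\nabla\Psi=k$. Along a line in $u$ we have $\ddot\Psi=-\rho Q(f)$, where $\dot\rho$ is determined by $\dot\kappa=0$. This condition says that $f$ is $Q$-orthogonal to $g$. The circle of polar angles has length $2\pi$. By Wirtinger's inequality, $Q$ is nonnegative on functions of mean zero, so it is not negative definite on any plane. As $Q(g)\le-2\delta<0$, we get $Q(f)\ge0$. Hence $\ddot\Psi\le0$.

Step 2: the case $\kappa_0\ge0$. Since $d\ge3$, there is exactly one maximal gap, say the first, and $\kappa_0<\pi$. We have
\[
\sin a_1\sin a_2\sin\psi_1=\rho^{-1}\sqrt{\rho^2-A_1^2}\;\sin\sigma_1 .
\]
So $\pi-\psi_1$ grows like $\sqrt{\rho-\rho_0}$, while the other $\psi_j$ are smooth in $\rho$. Therefore $\kappa>0$ for $\rho$ slightly larger than $\rho_0$, and then for all $\rho>\rho_0$. Thus $\rho(u)=\rho_0=A_1$, and $\Psi$ agrees at $u$ with the analytic function
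\[
\Psi_0=\pi A_1+\tfrac\pi2(u_1+u_2)-\sum_{j\ne1}S_j(u_j,u_{j+1},A_1).
\]
Its gradient is $k+\kappa_0\nabla A_1$.

In the first gap $u=A_1\cos(s-s_0)$. Along a line in $u$ we have $f_1=\dot s_0=-f_2$ and $\ddot A_1=A_1\dot s_0^2$. Hence
\[
\ddot\Psi_0=-A_1\Big(\sum_{j\ne1}Q_j(f)-\kappa_0f_1^2\Big).
\]
By \eqref{Q-integral}, the sum is $\int(f_\tau^2-f^2)$ over an interval of length $\pi-\kappa_0$, with boundary values $-f_1$ and $f_1$. The minimum of this integral is $2f_1^2\tan(\kappa_0/2)\ge\kappa_0f_1^2$. For $\kappa_0=0$ this is Wirtinger's inequality for antiperiodic functions. So $\ddot\Psi_0\le0$.

Step 3: joining the two cases. The minimizer $\rho(u)$ is unique, hence continuous. Therefore the right side of \eqref{gradient} is continuous. On a closed segment in the interior of $\U$, the function $\kappa_0$ is continuous, and it is analytic near each of its zeros. So it either vanishes identically or has finitely many zeros. The segment thus splits into finitely many pieces on which $\Psi$ is concave with derivative given by \eqref{gradient}. Hence $\Psi$ is $C^1$ and concave. Finally, $k_j\in[0,\pi]$ and $\kappa\in[0,\pi]$ at $\rho(u)$, which gives the Lipschitz bound.
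\end{proof}

\section{Convergence to the Convex Polyhedron}\label{sec-convergence}
\subsection{A Herglotz inequality at a vertex}
Fix a vertex $x_i$ of $P$ and again drop the index, so that $\theta^*\in\R^d$. Let $\gamma(s)$ be the unit vector in $\R^3$ that corresponds to the direction $s\in\R/\omega\Z$, and put $\gamma_j=\gamma(\varphi_j)$. Then $\gamma$ is a closed convex spherical polygon with exterior angles $\theta^*_j$. If $P$ is a polygon, $\gamma$ is an arc traversed twice. The vectors $\gamma_j$ span the tangent cone $\mathcal K$ of $P$.

For $y\in\mathcal K$ put $u^y(s)=y\cdot\gamma(s)$. The jump of $\gamma'$ at $\varphi_j$ is zero or an inner normal of a supporting plane of $\mathcal K$. Hence
\[
0\le m_j(u^y)\le2|y|,
\]
and in particular $u^y\in\U$. Define the \emph{defect}
\[
D(u)=\ip{\theta^*}{u}-\Psi(u).
\]
It is convex and homogeneous by Theorem \ref{concave}, and therefore subadditive.

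\begin{lemma}\label{zero-defect}
We have $D(u^y)=0$ for all $y\in\mathcal K$. If $y$ is in the relative interior of $\mathcal K$ and is parallel to no $\gamma_j$, then $k=\theta^*$ and $\kappa=0$ at $(u^y,|y|)$.
\end{lemma}

\begin{proof}
By continuity we may assume that $y$ is as in the second sentence. For $\rho=|y|$, the triangle $T_j$ is congruent to the one with vertices $y/|y|,\gamma_j,\gamma_{j+1}$.

If $\mathcal K$ has interior, these triangles are nondegenerate and tile the polygon. So $k=\theta^*$ and $\kappa=0$, and $|y|$ minimizes $F(u^y,\cdot)$ by Proposition \ref{monotone}.

If $\mathcal K$ is flat, then $|y|=\rho_0$. One triangle on each sheet has $\psi_j=\pi$ and the others have $\psi_j=0$. Again $k=\theta^*$ and $\kappa=0$. For $\rho>|y|$, the triangles over one sheet join into a single nondegenerate triangle, whose apex angle is less than $\pi$. So $\kappa>0$ there, and $|y|$ is again the minimizer.

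In both cases \eqref{dF} gives $\Psi(u^y)=\ip{\theta^*}{u^y}$.
\end{proof}

Let $o=\frac1n\sum_lx_l$, and put $y^*=o-x_i\in\mathcal K$. The next lemma gives a direction at which $\Psi$ is well conditioned, however flat $P$ may be.

\begin{lemma}\label{good-direction}
There is $y^\circ$ in the relative interior of $\mathcal K$ such that, with $u^\circ=u^{y^\circ}$,
\begin{description}
\item[(1)] $y^*-y^\circ\in\mathcal K$ and $|y^\circ|\le1$;
\item[(2)] $u^\circ\ge c$ on all of $\R/\omega\Z$;
\item[(3)] $m_j(u^\circ)\ge c\,(\theta^*_j)^2$ for all $j$;
\item[(4)] the angle between $y^\circ$ and each $\gamma_j$ lies in $[c,\pi/2]$.
\end{description}
\end{lemma}

\begin{proof}
Let $N$ be the set of unit vectors $\nu$ with $\nu\cdot\gamma\ge0$ everywhere. It is a spherical polygon of area $\delta$ with sides $\theta^*_j$. By the divergence theorem,
\[
y_1:=\sum_j\theta^*_j\gamma_j=2\int_N\nu\,d\nu .
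\]
The zone $\{0\le\nu\cdot\gamma(s)\le t\}$ has area $2\pi t$. Hence $y_1\cdot\gamma(s)\ge\delta^2/(2\pi)$ for all $s$.

Put $t_0=\delta^2/(8\pi n)$ and $y_2=y_1+t_0\sum_j\gamma_j$. One of $\gamma_1,\gamma_2$, call it $\gamma_l$, makes an angle at least $\sigma_1/2$ with $y_2$. For $0\le t\le t_0$, the vector $y=y_2+t\gamma_l$ satisfies $u^y\ge\delta^2/(4\pi)$. As $t$ varies, its direction sweeps a great arc of length at least $c$. Since $d<n$, some value of $t$ gives (4). Next,
\[
m_j(u^y)\ge t_0\,m_j(u^{\gamma_{j+1}})=t_0\sin\sigma_j\,(1-\cos\theta^*_j),
\]
which gives (3).

The face angles of $P$ lie in $[c,\omega/2]\subset[c,\pi-c]$. So every $\gamma_j$, and hence $y$, is a combination of the edge directions at $x_i$ with coefficients in $[0,1/c]$. On the other hand, $y^*=\frac1n\sum_l(x_l-x_i)$ is a combination of all these directions with coefficients at least $c$. Thus $y^\circ=cy$ satisfies (1)--(4) for a suitable $c$.
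\end{proof}

\begin{proposition}\label{herglotz}
We have $D\ge0$ on $\U$. Moreover,
\begin{equation}\label{defect-bound}
D(u^\circ+t\Gamma_j)\le t^{5/4}/c\qquad(0\le t\le1,\ 1\le j\le d).
\end{equation}
\end{proposition}

\begin{proof}
We first show that, for $u$ in the interior of $\U$,
\begin{equation}\label{holder}
\|\nabla\Psi(u)-\theta^*\|\le\|u-u^\circ\|^{1/4}/c .
\end{equation}
Put $t=\|u-u^\circ\|$ and $\rho^\circ=|y^\circ|$. Since $\nabla\Psi$ is bounded by $1/c$, we may assume that $t$ is smaller than a suitable $c$.

Near $(u^\circ,\rho^\circ)$, all sides of all $T_j$ lie in $[c,\pi-c]$, by Lemma \ref{good-direction}(4). The cosines of their angles are then $(1/c)$-Lipschitz functions of $(u,\rho)$. So the angles are H\"older continuous with exponent $1/2$ and constant $1/c$.

Let $\rho_1=\max(\rho^\circ,\rho_0(u))$. Since $\rho_0(u^\circ)\le\rho^\circ$, we have $\rho_1\le\rho^\circ+t/c$. By Lemma \ref{zero-defect}, $|\kappa(u,\rho_1)|\le\sqrt t/c$. For $\rho_0(u)<\rho\le2\rho^\circ$, Lemma \ref{good-direction}(2) gives $g\ge c$. By \eqref{kappa-rho},
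\[
\rho\,\partial_\rho\kappa\ge(\min g)^2(2\pi-\kappa),
\]
so $\partial_\rho\kappa\ge c$ wherever $\kappa\le1$ in this range. Starting from $\rho_1$, we therefore reach a zero of $\kappa$, or the endpoint $\rho_0(u)$ with $\kappa\ge0$, within distance $\sqrt t/c$. Hence
\[
|\rho(u)-\rho^\circ|\le\sqrt t/c,\qquad0\le\kappa(u,\rho(u))\le\sqrt t/c .
\]
The H\"older bound now gives $\|k-\theta^*\|\le t^{1/4}/c$ at $(u,\rho(u))$, and \eqref{holder} follows from \eqref{gradient}.

By concavity and homogeneity, $\Psi(v)\le\ip{\nabla\Psi(u)}{v}$ for all $v\in\U$ and all interior $u$. Letting $u\to u^\circ$ gives $D(v)\ge0$. To get \eqref{defect-bound}, integrate \eqref{holder} along interior segments that tend to the segment from $u^\circ$ to $u^\circ+t\Gamma_j$, and use $D(u^\circ)=0$.
\end{proof}

\subsection{Global rigidity and convergence of the flow}
At each vertex put $u^*_i(s)=(o-x_i)\cdot\gamma_i(s)$, and write $u^*_{ij}=u^*_i(\varphi_{ij})$. Since $|o-x_i|\le1$, all kinks of $u^*_i$ lie in $[0,2]$.

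\begin{lemma}\label{path-inequality}
For every $ij\in\E$ we have $u^*_{ij}+u^*_{ji}\le\ell_{ij}$, with equality if $ij$ is an edge of $P$.
\end{lemma}

\begin{proof}
Let $x(t)$ be the path in $\R^3$, parametrized by arc length. Then
\[
u^*_{ij}+u^*_{ji}=\big[(x-o)\cdot\dot x\big]_0^{\ell_{ij}}=\ell_{ij}+\sum(x-o)\cdot\Delta\dot x ,
\]
where the sum runs over the points at which the path crosses an edge. At such a point the jump $\Delta\dot x$ is an inner normal of a supporting plane of $P$. Since $o\in P$, every term of the sum is nonpositive. For an edge the sum is empty.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-potential}]
Put $M=\sum_{\E}\ell_{ij}\theta^*_{ij}$. Proposition \ref{herglotz} gives $\Phi_i(\theta^*_i)=0$, so $G(\theta^*)=M$. Fix $\theta\in[0,\pi]^{\E}$ and a vertex $i$. Put $\eta=G(\theta)-M$ and $\mu=\theta_i-\theta^*_i$. We proceed in three steps.

Step 1: a variational inequality. In \eqref{def-G}, test $\Phi_l$ with $u^*_l$ for $l\ne i$, and test $\Phi_i$ with any $u$ whose kinks lie in $[0,3]$. Lemmas \ref{zero-defect} and \ref{path-inequality} give
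\[
\sum_l\Psi_l(u^*_l)=\sum_l\ip{\theta^*_l}{u^*_l}=M,\qquad
\sum_l\ip{\theta_l}{u^*_l}\le\sum_{\E}\ell_{jl}\theta_{jl}.
\]
Therefore
\begin{equation}\label{variational}
\ip{\mu}{u-u^*_i}\ge-\eta-D(u).
\end{equation}
The choice $u=u^*_i$ shows that $\eta\ge0$. In proving \eqref{stability} we may assume that $\eta\le1$. We may also replace $\eta$ by any slightly larger positive number.

Step 2: two families of tests. Let $z=\sum_j\mu_j\Gamma_j$, so that $z_j=\ip{\mu}{\Gamma_j}$ and $|z|\le1/c$. Write $m^\circ_j=m_j(u^\circ)$. By Lemmas \ref{zero-defect} and \ref{good-direction}(1), the function $u^*_i-u^\circ$ is an admissible test and has zero defect. So \eqref{variational} gives
\[
\sum_jm^\circ_jz_j=\ip{\mu}{u^\circ}\le\eta .
\]
Next take $u=u^*_i+t\Gamma_j$ with $t=\eta^{4/5}$. By subadditivity, $D(u)\le D(u^\circ+t\Gamma_j)$. Then \eqref{defect-bound} and \eqref{variational} give
\begin{equation}\label{z-lower}
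z_j\ge-\eta^{1/5}/c .
\end{equation}
Combining these two estimates with Lemma \ref{good-direction}(3), we obtain
\begin{equation}\label{z-small}
\sum_jm^\circ_j|z_j|\le\eta^{1/5}/c,\qquad\sum_j\theta^*_j|z_j|\le\eta^{1/10}/c .
\end{equation}

Step 3: an energy estimate. Put $\zeta=z/u^\circ$. The function $(u^\circ)^2\zeta'=u^\circ z'-z(u^\circ)'$ is constant in each gap, and jumps by $u^\circ_j\mu_j-z_jm^\circ_j$ at $\varphi_j$. Integrate its derivative against $\zeta^+=\max(\zeta,0)$. Since $\theta_i\ge0$, we have $-\mu_j\le\theta^*_j$. Hence, by \eqref{z-small},
\[
\int(u^\circ)^2\big((\zeta^+)'\big)^2ds=-\sum_j\mu_jz_j^++\sum_j\zeta_j^+z_jm^\circ_j\le\eta^{1/10}/c .
\]
So the oscillation of $\zeta^+$ is at most $\eta^{1/20}/c$. Since $\sum_jm^\circ_j=\int u^\circ\,ds\ge c$, some $m^\circ_j$ is at least $c$, and there $|\zeta_j|\le\eta^{1/5}/c$ by \eqref{z-small}. Together with \eqref{z-lower}, this gives $\|z\|\le\eta^{1/20}/c$. The numbers $\mu_j$ are the kinks of $z$, so \eqref{stability} follows. In particular the minimizer is unique.

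Finally, the gradient flow of a lower semicontinuous convex function exists for all time, and the function does not increase along it \cite[Chapter III]{Br}. By convexity,
\[
\frac{d}{dt}|\theta-\theta^*|^2\le-2\big(G(\theta)-M\big).
\]
Thus $G(\theta(t))-M\le|\theta(0)-\theta^*|^2/(2t)$, and \eqref{stability} gives $\theta(t)\to\theta^*$.
\end{proof}

\subsection{Computation of the polyhedron}
We use the following form of the ellipsoid method. Let $f$ be a convex function on a cube $[0,a]^N$, where $1\le a\le4$, with Lipschitz constant at most $L\ge2$. Suppose that an oracle returns the values of $f$ to any requested accuracy. Then a rational point with $f\le\min f+\eta$ can be found in oracle-polynomial time in $N$, $\log L$ and $\log(1/\eta)$. This is the reduction of weak optimization to weak membership for centered convex bodies \cite[Section 4.3]{GLS}, applied to a truncated epigraph of $f$.

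\begin{proof}[Proof of Theorem \ref{thm-algorithm}]
Step 1: the dihedral angles. By Lemma \ref{evaluation} in Appendix \ref{app-evaluation}, $\Psi_i$ can be evaluated in polynomial time. By Theorem \ref{concave}, the function maximized in \eqref{def-G} is concave and $(1/c)$-Lipschitz in the kinks, which range over the cube $[0,3]^d$. So the ellipsoid method evaluates $\Phi_i$, and hence $G$, in polynomial time.

The function $G$ is convex and $(1/c)$-Lipschitz on $[0,\pi]^{\E}$. A second application of the ellipsoid method, together with \eqref{stability}, gives a rational $\theta$ with
\[
\max_{\E}|\theta_{ij}-\theta^*_{ij}|\le\eta,\qquad\eta=\eps\Lambda^{-C}.
\]
The time is polynomial in $n$, $\log\Lambda$ and $\log(1/\eps)$.

Step 2: a spanning tree of edges. Let $H$ be the graph of the paths with $\theta_{ij}>\eta$. These paths are edges of $P$, and every other edge of $P$ has $\theta^*_{ij}\le2\eta$. We claim that $H$ is connected.

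Otherwise let $I$ be the vertex set of a component. The normal cones of the vertices in $I$ cut out a region of the unit sphere with area
\[
A=\sum_{i\in I}\delta_i\in[1/\Lambda,\,4\pi-1/\Lambda].
\]
The length of its boundary is the sum of $\theta^*_{ij}$ over the edges leaving $I$, which is at most $n^2\eta$. The spherical isoperimetric inequality gives $(n^2\eta)^2\ge A(4\pi-A)\ge2\pi/\Lambda$. This contradicts the choice of $\eta$. So we may choose a spanning tree of $H$.

Step 3: the coordinates. After reflecting $P$ if necessary, $\gamma_i\times\gamma_i'$ is the inner normal of the corresponding face at every vertex. Consider the frames
\[
E_i(s)=(\gamma_i,\ \gamma_i',\ \gamma_i\times\gamma_i')\in SO(3).
\]
Along a gap of length $\sigma$, the frame turns by $\sigma$ about its third vector. At $\varphi_{ij}$ it turns by $\theta^*_{ij}$ about its first vector. For an edge $ij$ of $P$,
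\[
E_j(\varphi_{ji}-)=E_i(\varphi_{ij}+)\operatorname{diag}(-1,-1,1),\qquad x_j=x_i+\ell_{ij}\gamma_i(\varphi_{ij}).
\]
Move $P$ so that $x_1=0$ and one frame at $x_1$ is the identity. These rules then determine all $x_i$ along the spanning tree.

Apply the same rules with $\theta$ in place of $\theta^*$, rounding each operation to accuracy $\eta$. Each frame is a product of $O(n^2)$ rotations, each with error $O(\eta)$. So the resulting points satisfy $|p_i-x_i|\le Cn^3\eta\le\eps$.
\end{proof}

\appendix
\section{Separation of directions and evaluation of the potential}
\subsection{Proof of Lemma \ref{separation}}\label{app-sep}
We use the hinge comparison theorem for convex surfaces \cite[Chapter 10]{BBI}. If two shortest paths leave a point at a given angle, then their other ends are no farther apart than those of the corresponding plane hinge.

Let the paths $ij$ and $il$ make an angle $\sigma$ at $i$, with $a=\ell_{ij}\le\ell_{il}$. Let $b$ be the distance from $j$ to $l$. The point of $il$ at distance $a$ from $i$ lies within $a\sigma\le\sigma$ of $j$. Hence
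\[
a+b-\ell_{il}\le\sigma .
\]
Any two directions at $j$ make an angle of at most $\omega_j/2=\pi-\delta_j/2$. So
\[
\ell_{il}^2\le a^2+b^2+2ab\cos(\delta_j/2),
\]
and therefore
\[
\sigma\ge a+b-\ell_{il}\ge\frac{ab}{a+b}\big(1-\cos(\delta_j/2)\big)\ge c .
\]
For the upper bound, each gap is contained in a face angle of $P$. A face angle is at most the sum of the other face angles at the same vertex, so it is at most $\omega_i/2\le\pi-c$. \qed

\subsection{Evaluation of the vertex potential}\label{app-evaluation}
\begin{lemma}\label{evaluation}
Given rational kinks in $[0,3]$ and $\eta\in(0,1/4)$, one can compute $\Psi(u)$ with error $O(n\eta)$. The time is polynomial in $n$, $\log\Lambda$, $\log(1/\eta)$ and the length of the input.
\end{lemma}

\begin{proof}
Choose rational numbers $\rho_*\in[\rho_0+\eta,\rho_0+2\eta]$ and $R$ with $1+17\rho_0/\delta\le R\le1/c$. By \eqref{proper} we have $F(u,R)>F(u,\rho_0)$. Hence $\kappa>0$ on $[R,\infty)$, by Proposition \ref{monotone}.

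On $[\rho_*,R]$ we have $w,h\ge\eta$. So $\kappa$ and $F=\ip{k}{u}+\rho\kappa$ can be computed to any accuracy in polynomial time from the cosine law. Also $|g|\le R/\eta$ on this interval. Put
\[
\eta'=\frac{\delta}{2+R^2/\eta^2}.
\]
By \eqref{kappa-lower}, $\partial_\rho\kappa>0$ at every point of $[\rho_*,R]$ where $0\le\kappa\le\eta'$. Thus $\kappa$ cannot cross the levels $0$ and $\eta'$ downwards.

Computing $\kappa(\rho)$ to accuracy $\eta'/4$ certifies at least one of the inequalities $\kappa(\rho)\le\eta'$ and $\kappa(\rho)>0$. Bisection therefore finds $\rho_-<\rho_+\le\rho_-+\eta$ such that $\kappa\le\eta'$ on $[\rho_*,\rho_-)$ and $\kappa>0$ on $[\rho_+,\infty)$. Since $\partial_\rho F=\kappa$ and $|\kappa|\le\pi(n+2)$ everywhere,
\[
0\le F(u,\rho_-)-\Psi(u)\le\eta'R+O(n\eta)=O(n\eta).\qedhere
\]
\end{proof}

\section{Proof of Corollary \ref{cor-input}}\label{app-input}
For (1), take the given edges as $\E$. They are segments in $\partial P$, hence shortest paths. The table is computed by the cosine law. The distance between two vertices is at least the smallest altitude of a triangle, and the logarithm of this altitude is bounded in absolute value by a polynomial in the input size. The least curvature is found, up to a factor of two, by doubling the precision. This gives $\Lambda$, and Theorem \ref{thm-algorithm} applies.

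For (2) we use three known results.
\begin{description}
\item[(a)] The intrinsic Delaunay triangulation of a closed surface glued from triangles can be computed on a real RAM in time polynomial in $n$ and $\log r$ \cite{Du}.
\item[(b)] From this triangulation, the shortest paths from a given point can be computed on a real RAM in time polynomial in $n$ \cite{LOSS}.
\item[(c)] There is an absolute constant $\alpha>0$ with the following property. If a homeomorphism between closed convex surfaces of intrinsic diameter at most $1$ changes intrinsic distances by at most $\eta$, then it changes distances in $\R^3$ by at most $C\eta^\alpha$ \cite{Vo}. Doubly covered polygons are included by passing to a limit.
\end{description}

We first bound the curvatures away from zero by a small change of the metric. Let $K\ge0$ be the vector of curvatures, and let $K_{av}$ have all entries equal to $4\pi/n$. For $v\in\R^n$, multiply the length of each edge $ij$ by $1+t(v_i+v_j)$. The derivative of the curvature at $t=0$ is $Lv$, where $L$ is the cotangent Laplacian \cite{Luo}. Its quadratic form is twice the Dirichlet energy of the piecewise linear interpolant. So its nonzero eigenvalues are at least $(rn)^{-C}$, and its kernel consists of the constants.

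Solve $Lv=K_{av}-K$ with $\sum v_i=0$. Then $\|v\|\le(rn)^C$, and the new metric $X_t$ has curvatures
\[
(1-t)K+tK_{av}+O\big(t^2(rn)^C\big).
\]
It is enough to compute $K$ and $v$ to accuracy $t$. For $t\le(rn)^{-C}$, all these curvatures are at least $t/n$. Moreover, the piecewise affine map from the given surface to $X_t$ changes distances by at most $t(rn)^C$.

By (a) and (b), we can compute a table for $X_t$ with one shortest path for each pair of vertices. Its condition number is at most $(rn)^C/t$. Theorem \ref{thm-algorithm} then computes the realization $P_t$ of $X_t$.

By (c), the distances in $\R^3$ between corresponding vertices on the two realizations differ by at most $t^\alpha(rn)^C$. The centered Gram matrices $B,B'$ of the two point sets differ in trace norm by a quantity of the same form. After a suitable isometry, the sum of the squared distances between corresponding points is at most
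\[
\operatorname{tr}(B^{1/2}-B'^{1/2})^2\le\|B-B'\|_{\mathrm{tr}},
\]
by the Powers--St{\o}rmer inequality \cite{PS}. Each realization is the convex hull of its $n$ points. So the choice $t=(\eps/rn)^C$ puts $P_t$ within Hausdorff distance $\eps/2$ of the required polyhedron. Since $\log(1/t)=O(\log(rn/\eps))$, the total time is polynomial. \qed

\end{document}
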